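\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Si}{\mathrm{Si}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ord}{\mathrm{ord}}
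\newcommand{\coh}{\mathrm{coh}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\le}{\leqslant}
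\renewcommand{\ge}{\geqslant}

\title[On $p$-adic regulators at arbitrary slope]{On $p$-adic regulators for $\GSp(4)$, $\GSp(4)\times\GL(2)$ and $\GSp(4)\times\GL(2)\times\GL(2)$ at arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a formula for the $p$-adic regulators of the motivic classes for $\GSp_4$, $\GSp_4\times\GL_2$ and $\GSp_4\times\GL_2\times\GL_2$ in terms of overconvergent coherent cohomology. The only hypothesis at $p$ is that the representation of $\GSp_4$ is unramified. The formula holds for all slopes, critical ones included, and for all weights in which the classes are defined. It does not depend on any vanishing conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Pushing forward from a product of two modular curves gives Galois cohomology classes for $\GSp_4$ \cite{LSZ}, for $\GSp_4\times\GL_2$ \cite{HJS} and for $\GSp_4\times\GL_2\times\GL_2$ \cite{LZa}. Their arithmetic applications start from a formula for the Bloch--Kato logarithm at $p$. Loeffler and Zerbes \cite[Theorem 4.5.1]{LZb} express one coordinate of this logarithm as a cup product in coherent cohomology. They assume that all the automorphic representations are unramified at $p$, that the representation $\Pi$ of $\GSp_4$ is Klingen-ordinary of weight $(r_1+3,r_2+3)$ with $r_2\ge1$, and that there is no exceptional zero. Their proof is also conditional on a conjecture about Hecke eigenspaces in rigid cohomology.

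For $\GSp_4$ alone, the published version of \cite{LZ26} dispenses with the conjecture, partly by an argument of Boxer and Pilloni; it treats Klingen-ordinary $\Pi$ with $r_1-r_2\ge3$. Outside the ordinary case there are families of cohomology classes \cite{Roc} and $p$-adic $L$-functions \cite{LZc,GR}, but we know of no regulator formula. (For triple products of modular forms, the finite-slope case is due to Huang \cite{Hua}.)

In this paper we prove a regulator formula assuming at $p$ only that $\Pi$ is unramified. Order the Hecke parameters of $\Pi$ in any way such that $\alpha\delta=\beta\gamma$. Let $\eta\in\Fil^1\DD_{\mathrm{cris}}(V_\Pi)$ be killed by $(\varphi-\alpha)(\varphi-\beta)$; there is always a non-zero such vector. We show that $\eta$ has a canonical overconvergent lifting $\eta^\dagger$, and that for $p$-stabilised modular forms $\mu_1,\mu_2$, cuspidal or Eisenstein,
\[
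\Big(1-\frac{p^h}{\alpha\fb_1\fb_2}\Big)\Big(1-\frac{p^h}{\beta\fb_1\fb_2}\Big)\Reg_\eta(\mu_1\boxtimes\mu_2)
=-\Big\langle\eta^\dagger,\ \iota_*\big(\nabla^{-1}\mu_1^{[p]}\boxtimes\mu_2\big)\Big\rangle .
\]
See Theorem \ref{thm:main} for the precise statement. It has no condition on slopes, no regularity condition on the weights or Hecke parameters, and no exceptional case. In its $p$-depleted form it allows the $\GL_2$ representations to be arbitrarily ramified at $p$. In the Klingen-ordinary case it recovers the formula of \cite{LZb} without the conjecture (Corollary \ref{cor:ord}), and the right-hand side is then a value of a $p$-adic $L$-function. For non-ordinary $\Pi$ we show that it is a cup product with an overconvergent coherent class, but we do not identify it with a specialisation of the $p$-adic $L$-functions of \cite{GR}.

We use no syntomic cohomology beyond the fact that the classes are de Rham. We write each class as an extension and compare two splittings of it, using a primitive of a $p$-depleted form as in \cite{DR}. This approach to regulator formulae is that of Sangiovanni Vincentelli and Skinner, as adapted to triple products by Huang, Kazi and Marannino \cite{HKM}. Two geometric results take the place of ordinarity. A weak Lefschetz argument for the Hasse divisor lifts $\eta$ to the ordinary locus (Theorem \ref{thm:lift}). An algebraisation argument near the supersingular locus shows that this lifting respects the Hodge filtration (Theorem \ref{thm:koecher}).

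\section{Preliminaries}

\subsection{Conventions}

Let $p$ be a prime. Let $G=\GSp_4$, with standard basis $e_1,\dots,e_4$, and let $H=\GL_2\times_{\GL_1}\GL_2$ act on $\langle e_1,e_4\rangle\oplus\langle e_2,e_3\rangle$. Write $P$ for the Klingen parabolic, which stabilises $\langle e_1\rangle$, and $N_P$, $N_\Si$ for the Klingen and Siegel unipotent radicals. The parahoric subgroups $\Kl$, $\Si$, $\Iw$ and the groups $\Kl(p^n)$ have their usual meanings. Put
\[ \bd=\diag(1,1,p,p),\qquad \bt=\diag(1,p,p,p^2)^{-1}. \]
We use the normalisations of \cite{LZb,LZ26}. Thus the standard representation corresponds to $h^1$ of the universal abelian scheme, groups act by right translation, and the quotient by the canonical subgroup is translation by $\bd$.

Galois representations have coefficients in a large finite extension $L\subset\Cp$ of $\Qp$. De Rham, rigid and coherent cohomology are taken with coefficients in $\Cp$. Fix an isomorphism $\Cp\cong\mathbf{C}$. The \emph{weight $k$ part} of a space with a Frobenius is the sum of the generalised eigenspaces for the eigenvalues of absolute value $p^{k/2}$.

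\subsection{Branching laws}

Let $r_1\ge r_2\ge0$ and $t_1,t_2\ge 0$ be integers with $t_1+t_2\equiv r_1+r_2\bmod 2$ and
\[ |t_1-t_2|\le r_1-r_2\le t_1+t_2\le r_1+r_2 . \]
Put $q=\frac12(r_1+r_2-t_1-t_2)$, $h=2+q+t_1+t_2$ and $w=r_1+r_2+3$. Then $0\le q\le r_2$ and $q+t_1\le r_1$.

Let $\cV$ be the coefficient system for $G$ of highest weight $(r_1,r_2;r_1+r_2)$, and put $\cV^*=\cV^\vee(3)$. Let $\cW=\Sym^{t_1}\boxtimes\Sym^{t_2}$ be the coefficient system for $H$. The branching map of \cite[Proposition 2.2.2]{LZb} makes $\cW(h)$ a direct summand of the restriction of $\cV^*(-1)$.

Write $\sA$ for the filtered de Rham complex of $\cV^*$, and $\cN^0,\dots,\cN^3$ for the terms of its BGG complex. They lie in filtration degrees $-w$, $-r_1-2$, $-r_2-1$ and $0$. We abbreviate $\Fil^{-q}$ to $F$, so that
\begin{equation}\label{eq:bgg}
F\sA\simeq\cN^3[-3],\qquad \Fil^{-1-r_1}\sA/F\sA\simeq\cN^2[-2].
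\end{equation}

\subsection{Shimura varieties}\label{ss:shimura}

Fix a small tame level $K^p$, and write $Y(K_p)$ for the Siegel threefold of level $K^pK_p$. Put $Y_n=Y(\Kl(p^n))$, so $Y_0$ has good reduction. For $n\ge1$, the variety $Y_n$ classifies abelian surfaces with a cyclic subgroup $C$ of order $p^n$. Let $\cY_n^m$ be the dagger space where the surface has good reduction and $C$ is multiplicative, and let $\cY_n^\ord\subset\cY_n^m$ be its ordinary part. Both have smooth formal models, \'etale over that of $Y_0$ \cite[\S9]{Pil}. The canonical subgroup identifies $\cY_1^\ord$ with a subspace of $Y(\Iw)$.

On $P(\Zp)$-invariant vectors we have the operator
\[ U=\sum u\bt,\qquad u\in N_P(\Zp)/\bt N_P(\Zp)\bt^{-1}, \]
a sum of $p^4$ terms. It takes level $n$ to level $\max(n-1,1)$. Since $u\bt\in P(\Qp)$, it does the same on the cohomology of the spaces $\cY_n^m$ and $\cY_n^\ord$.

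Let $\gamma_p\in G(\Zp)$ have columns $e_1+e_2$, $e_2$, $e_3-e_4$, $e_4$. Let $Z_n$ be the Shimura variety for $H$ of level $K_{H,n}=H(\Zp)\cap\gamma_p\Kl(p^n)\gamma_p^{-1}$ at $p$, and $\iota_n:Z_n\to Y_n$ the finite unramified map given by $\gamma_p$ \cite[\S4.1]{LPSZ}. A point of $Z_n$ is a pair of elliptic curves with a subgroup $C\subset E_1\times E_2$ which injects into both factors. Hence $Z_{n+1}=Z_n\times_{Y_n}Y_{n+1}$, and
\[ \cZ_n:=\iota_n^{-1}(\cY_n^m)=\iota_n^{-1}(\cY_n^\ord). \]

\subsection{Frobenius and monodromy}\label{ss:HK}

Fix a branch of the logarithm and a Frobenius element in the Weil group of $\Qp$. Let $X$ be a smooth algebraic or dagger variety over $\Qp$ with finite-dimensional de Rham cohomology. The Hyodo--Kato isomorphism gives linear operators $\varphi$ and $N$ on $H^*_\dR(X)$ with the following properties.
\begin{itemize}
\item They are functorial, also for maps from a dagger variety to an algebraic one \cite[\S4]{CN21}, \cite{Sha}.
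\item If $X$ is algebraic, they are the operators given by $\DD_{\mathrm{pst}}$ of \'etale cohomology \cite{Bei}. The comparison respects Hodge filtrations and Gysin sequences \cite{DN}.
\item If $X$ is the generic fibre of a smooth weak formal $\Zp$-scheme, then $N=0$ and $\varphi$ is the Frobenius of rigid cohomology \cite{CN20}.
\end{itemize}
Our coefficient systems are cut out of powers of the universal abelian scheme by endomorphisms, so these statements also hold with coefficients.

\section{Automorphic representations and Galois cohomology}

\subsection{The setting}\label{ss:setting}

Let $\Pi$ be a globally generic, non-endoscopic, non-CAP cuspidal representation of $G$ contributing to the cohomology of $\cV$, in the arithmetic normalisation. We assume that $\pi=\Pi_p$ is unramified. It is then an irreducible principal series, and its Hecke parameters $\alpha,\beta,\gamma,\delta$ have weight $w$. We order them \emph{arbitrarily}, subject to $\alpha\delta=\beta\gamma$, and put
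\[ Q(X)=(X-\alpha)(X-\beta),\qquad\lambda=\alpha\beta/p . \]
Let $V_\Pi$ be the spin Galois representation and $D=\DD_{\mathrm{cris}}(V_\Pi)\otimes\Cp$. The filtration of $D$ jumps at $0$, $r_2+1$, $r_1+2$ and $w$, and $\varphi$ has eigenvalues $\alpha,\beta,\gamma,\delta$ \cite{Urb}. We fix
\[ \eta\in\Fil^1D\quad\text{with}\quad Q(\varphi)\eta=0 . \]
Non-zero choices exist, because $\ker Q(\varphi)$ has dimension at least $2$ and $\Fil^1D$ has codimension $1$.

Let $\TT$ be the spherical Hecke algebra away from $p$ and the level, and $\fm$ the maximal ideal attached to $\Pi$. We let $\TT$ act on the cohomology of $\cV^*$ by transposed correspondences. By the classification of the automorphic spectrum (see \cite[\S10]{LSZ} and \cite{LZ26}), the cohomology localised at $\fm$ is concentrated in degree $3$ and killed by $\fm$, and
\[ H^3_{\dR,c}(Y(K_p),\cV)_\fm=\DD\otimes\pi^{K_p},\qquad\text{where }\DD=H^3_{\dR,c}(Y_0,\cV)_\fm . \]
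The space $\DD$ is pure of weight $w$. We fix a test vector for $\Pi$ away from $p$; it embeds $D$ in $\DD$.

For $i=1,2$, let $\Sigma_i$ be one of the following, as in \cite[\S\S3.3--3.4]{LZb}:
\begin{itemize}
\item a cuspidal representation of $\GL_2$ of weight $t_i+2$, with Galois representation $V(\Sigma_i)$;
\item a space of Eisenstein series of weight $t_i+2$, with $V(\Sigma_i)=L(-1-t_i)$.
\end{itemize}
We suppose that the characters satisfy $\chi_\Pi\chi_{\Sigma_1}\chi_{\Sigma_2}=1$, and we impose no condition at $p$. Cases (A), (B) and (C) of \cite{LZb} are those with no, one and two cuspidal factors.

A test vector for $\Sigma_i$ is a Whittaker function or a Schwartz function, as in \emph{op.\ cit.} It gives a Galois-equivariant map from $V(\Sigma_i)$ to $H^1$ of a modular curve with coefficients in $\Sym^{t_i}$. The canonical vector $\nu_i\in\Fil^{t_i+1}\DD_\dR(V(\Sigma_i))$ maps to the class of a holomorphic modular form $\mu_i$. We say that $\omega=\mu_1\boxtimes\mu_2$ has \emph{level $n$}, for $n\ge 1$, if both test vectors are fixed by the matrices congruent to $\stbt{*}{*}{0}{1}$ modulo $p^n$. Then $\omega$ is a $\cW$-valued $2$-form on $Z_n$.

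\subsection{Klingen-type data at $p$}

We recall Bernstein's description of the Iwahori--Hecke algebra $\sH$ of $G(\Qp)$; see \cite{HKP}. It contains the commutative algebra $R=\Cp[A^{\pm1},B^{\pm1},S^{\pm1}]$, where
\[ A=[\Iw\,\bd\,\Iw],\qquad AB=p\,[\Iw\,\bt^{-1}\Iw],\qquad S=p^3\,[\diag(p,p,p,p)] . \]
The Weyl group permutes $A$, $B$, $S/B$ and $S/A$. Its invariants are central, and act on $\pi$ by evaluation at $(A,B,S)=(\alpha,\beta,\alpha\delta)$. Let $\bar R$ be the resulting $8$-dimensional quotient of $R$. It is generated by $1$ and $B$ as a $\Cp[A]$-module.

The invariants under the Weyl groups of the Siegel and Klingen Levi subgroups are
\[ R^\Si=\Cp[A^{\pm1},B+S/B,S^{\pm1}],\qquad R^\Kl=\Cp[A+B,(AB)^{\pm1},S^{\pm1}] . \]
Write $e_J$ for the idempotent of a compact group $J$, and $e_0$ for that of $G(\Zp)$. Then $\sH e_0=Re_0$ and $e_0\sH=e_0R$. For $J=\Si$ or $\Kl$, the algebra $R^J$ commutes with $e_J$, and $e_JRe_J=R^Je_J$. At Klingen level, $A+B$ acts as $[\Kl\,\bd\,\Kl]$, and $AB/p$ acts as the transpose of $U$. Fix a spherical vector $v_0\neq0$ of $\pi$.

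\begin{lemma}\label{lem:hecke}\
\begin{enumerate}
\item[(a)] We have $\pi^\Iw=\pi^\Si\oplus B\pi^\Si$.
\item[(b)] The map $v\mapsto(r\mapsto e_0rv)$ is an isomorphism $\pi^\Iw\cong\Hom(\bar R,\Cp v_0)$.
\item[(c)] There is a unique $v_1\in\pi^\Kl$ with $e_0v_1=v_0$ on which $A+B=\alpha+\beta$ and $AB=\alpha\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\sH$-module $\pi^\Iw$ is simple of dimension $8$, and $\dim\pi^\Si=4$. So $\pi^\Iw=Rv_0=R^\Si v_0+BR^\Si v_0$, which gives (a). The map in (b) is injective since $e_0\sH=e_0R$, hence bijective.

For (c), evaluation at $(\alpha,\beta,\alpha\delta)$ corresponds under (b) to an $R$-eigenvector, and we apply $e_\Kl$ to it. If $v\in\pi^\Kl$ is an $R^\Kl$-eigenvector with $e_0v=0$, then $e_0rv=e_0(e_\Kl re_\Kl)v=0$ for all $r\in R$. So $v=0$, which gives uniqueness.
\end{proof}

Poincar\'e duality and the vector $v_1$ define a map $\pr_1:H^3_{\text{\'et}}(Y_{1,\overline\QQ},\cV^*)\to V_\Pi^*$. At level $n$ we put $\pr_n=\lambda^{1-n}\pr_1\circ\,U^{n-1}$. These maps are compatible with pullback, since $\pr_1\circ\,U=\lambda\pr_1$.

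\subsection{Regulators}\label{ss:reg}

Put $W=V(\Sigma_1)\otimes V(\Sigma_2)(h)$. For $\omega$ of level $n$, pushing forward along $\iota_n$ and applying $\pr_n$ gives a class
\[ z(\omega)\in H^1(\QQ,V_\Pi^*\otimes W^*)=\operatorname{Ext}^1(W,V_\Pi^*) , \]
independent of $n$. This is the class of \cite[Proposition 3.6.4]{LZb} without its volume factor. It is de Rham at $p$, for any test data \cite[\S3.7]{LZb}.

The Weil--Deligne representation $D_W=\DD_\dR(W)\otimes\Cp$ is pure of some weight $w_0\ge1-w$ \cite{Sai97}. That is, $D_W=\bigoplus_{0\le k\le j}N^kP_j$, where $P_j$ is the kernel of $N^{j+1}$ on the weight $w_0+j$ part, and $N^j$ is injective on $P_j$. Let $E$ be a de Rham extension of $W$ by $V_\Pi^*$, and define $D_E$ similarly. As $D^*$ has weight $-w$, each $x\in P_j$ has a unique lifting $s(x)$ to the part of $D_E$ of weight $>-w$. Setting $s(N^kx)=N^ks(x)$ for $k\le j$ defines a splitting $s:D_W\to D_E$.

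\begin{definition}
Let $x\in FD_E$ be a lifting of $\nu_1\otimes\nu_2\in FD_W$. We set
\[ \log_\eta(E)=\big\langle\eta,\ x-s(\nu_1\otimes\nu_2)\big\rangle,\qquad \Reg_\eta(\omega)=\log_\eta z(\omega). \]
\end{definition}

This is independent of $x$, since $FD^*$ is the annihilator of $\Fil^{q+1}D=\Fil^1D$, and it is linear in $E$. If $E\in H^1_{\mathrm e}$, then $D_E$ splits as a $(\varphi,N)$-module, and the splitting must be $s$. So $\log_\eta$ is then the pairing of the Bloch--Kato logarithm with $\eta\otimes\nu_1\otimes\nu_2$, as in \cite[\S3.7]{LZb}; compare \cite[\S3]{HKM}. The definition also applies when $H^1_{\mathrm e}\ne H^1_{\mathrm g}$.

\begin{note}
The sign of $z(\omega)$ depends on conventions for boundary maps. We fix it by Proposition \ref{prop:ext} below. Comparisons with \cite{LZb} are up to this conventional sign.
\end{note}

\section{Coherent cup products}

\subsection{Classes from $\Pi$}

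The following two theorems are proved in \S\ref{sec:geom}.

\begin{theorem}\label{thm:lift}
There is a canonical linear form $\eta^\dagger$ on $H^3_\dR(\cY_1^\ord,\cV^*)$ whose composite with restriction from $Y_1$ is $\langle\eta,\pr_1(-)\rangle$. It is killed by $\fm$, satisfies $\eta^\dagger\circ U=\lambda\eta^\dagger$, and vanishes on the parts of weight $\ne-w$.
\end{theorem}

We put $\eta_n^\dagger=\lambda^{1-n}\eta^\dagger\circ U^{n-1}$, a linear form on $H^3_\dR(\cY_n^\ord,\cV^*)$ with the same properties at level $n$. By restriction it is also defined on $H^3_\dR(\cY_n^m,\cV^*)$.

\begin{theorem}\label{thm:koecher}
Let $\phi\in H^0(\cY_n^m,\cN^3)$. For all large $k$, the section $U^k\phi$ is the restriction of a classical Siegel modular form on $Y_1$.
\end{theorem}

A classical form has its de Rham class in $\Fil^0$, so it pairs to zero with $\eta$. Hence $\eta_n^\dagger$ kills the image of the first map in the exact sequence
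\begin{equation}\label{eq:three}
H^0(\cY_n^m,\cN^3)\longrightarrow H^3_\dR(\cY_n^m,\cV^*)\longrightarrow H^3(\cY_n^m,\sA/F\sA).
\end{equation}
By \eqref{eq:bgg}, the group $H^1(\cY_n^m,\cN^2)$ maps to the last term.

\begin{definition}\label{def:pairing}
A class $\kappa\in H^1(\cY_n^m,\cN^2)$ is \emph{admissible} if, for some $T\in1+\fm$, the image of $T\kappa$ in $H^3(\cY_n^m,\sA/F\sA)$ lifts to a de Rham class $y$. In that case we put $\langle\eta^\dagger,\kappa\rangle=\eta_n^\dagger(y)$.
\end{definition}

If $(T',y')$ is another choice, then $T'y-Ty'$ comes from $H^0(\cY_n^m,\cN^3)$. So the pairing is well defined.

\subsection{Classes from $\GL_2$}

Let $\mathcal I_n$ be the dagger affinoid in the modular curve of level $\stbt{*}{*}{0}{1}\bmod p^n$ where the elliptic curve has good reduction and the subgroup is multiplicative. Its geometric special fibre is an Igusa curve.

\begin{lemma}\label{lem:prim}
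If $U_p\mu_1=0$, then the map $\DD_\dR(V(\Sigma_1))\to H^1_\dR(\mathcal I_n,\Sym^{t_1})$ is zero. In particular $\mu_1=\nabla\epsilon$ for some section $\epsilon$ of $\Sym^{t_1}$ over $\mathcal I_n$.
\end{lemma}

\begin{proof}
The image is killed by $U_p$. The matrix $\stbt100p$ acts on the target by the theory of the canonical subgroup, and $U_p\stbt100p=p\stbt p00p$. The target is finite-dimensional, so $U_p$ is bijective on it.
\end{proof}

We take $\epsilon$ with the same central character as $\mu_1$, so that $\epsilon\boxtimes\mu_2$ is a primitive of $\omega$ on $\cZ_n$. In the unit-root basis, the coordinates of $\epsilon$ are multiples of the forms $\theta^{-1-j}\mu_1$ for $0\le j\le t_1$, up to a constant if $t_1=0$.

In the de Rham complex of $\cW(h)$, the form $\omega$ lies in $F$, and $\epsilon\boxtimes\mu_2$ lies in $\Fil^{-1-q-t_1}\subset\Fil^{-1-r_1}$. So $\epsilon\boxtimes\mu_2$ is a $1$-cocycle in $\Fil^{-1-r_1}/F$. By \eqref{eq:bgg}, its pushforward is a class
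\[ \kappa(\omega)=\iota_{n,*}(\epsilon\boxtimes\mu_2)\in H^1(\cY_n^m,\cN^2). \]
Here the pushforward is the boundary map of the residue sequence \eqref{eq:residue}.

\subsection{Statement of the main theorem}

If $\Sigma_i$ is unramified at $p$, let $\fa_i,\fb_i$ be its Hecke parameters, in either order. In the Eisenstein case we take $(\fa_i,\fb_i)=(p^{t_i+1},\chi_{\Sigma_i}(p))$. If $U_p\mu_i=\fa_i\mu_i$, then the \emph{$p$-depletion} $\mu_i^{[p]}=\mu_i-\fb_i^{-1}\stbt100p\mu_i$ is killed by $U_p$.

\begin{theorem}\label{thm:main}
Let $\Pi$, $\eta$, $\Sigma_1$ and $\Sigma_2$ be as in \S\ref{ss:setting}, with any test data away from $p$.
\begin{enumerate}
\item[(i)] Let $\omega=\mu_1\boxtimes\mu_2$ have level $n$, with $U_p\mu_1=0$. Then $\kappa(\omega)$ is admissible, the number $\Per_\eta(\omega)=\langle\eta^\dagger,\kappa(\omega)\rangle$ is independent of $\epsilon$, and
\[ \Reg_\eta(\omega)=-\Per_\eta(\omega). \]
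\item[(ii)] Suppose that the $\Sigma_i$ are unramified at $p$, and that $\mu_i$ has level $\Gamma_0(p)$ and $U_p$-eigenvalue $\fa_i$. Then
\[ \Big(1-\frac{p^h}{\alpha\fb_1\fb_2}\Big)\Big(1-\frac{p^h}{\beta\fb_1\fb_2}\Big)\Reg_\eta(\mu_1\boxtimes\mu_2)=-\Per_\eta\big(\mu_1^{[p]}\boxtimes\mu_2\big). \]
\end{enumerate}
\end{theorem}

\begin{remark}
For weight reasons, the Euler factor can vanish only in case (B), with Eisenstein series of weight $2$. When it does, the theorem says that the period is zero.
\end{remark}

\begin{remark}
The theorem applies to each of the pairs $\{\alpha,\beta\}$, $\{\alpha,\gamma\}$, $\{\delta,\beta\}$ and $\{\delta,\gamma\}$, so it is new even for ordinary $\Pi$. Suppose that the parameters are distinct, and that $\Fil^1D$ contains neither the $\{\alpha,\delta\}$-eigenplane nor the $\{\beta,\gamma\}$-eigenplane. Then the resulting vectors $\eta$ span all of $\Fil^1D$. Indeed, in an eigenbasis, the support of the linear form defining $\Fil^1D$ is connected in the graph having these four pairs as edges.
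\end{remark}

\section{The relation to $p$-adic $L$-functions}

\subsection{An overconvergent coherent class}

Let $X_n$ be a toroidal compactification of $Y_n$, with boundary $\partial$, and let $\cX_n^m$ be its multiplicative locus. We use canonical extensions of all bundles. The proof of Lemma \ref{lem:prim} works with the cusps included, so $\kappa(\omega)$ extends to a class in $H^1(\cX_n^m,\cN^2)$.

The operator $U$ is compact on $R\Gamma(\cX_1^m,\cN^i)$ \cite[\S13]{Pil}. So the generalised eigenspace for $\fn=(\fm,U-\lambda)$ is a finite-dimensional direct summand in the cohomology of the $\cN^i$, and hence in that of $\sA$, $F\sA$ and $\sA/F\sA$. Serre duality identifies the dual of $H^1(\cX_1^m,\cN^2)_\fn$ with $H^2_c(\cX_1^m,\cN^1(-\partial))_\fn$, where transposed operators are used. Let $\nu$ be the image of $\eta$ in $\Fil^1D/\Fil^{r_2+2}D$.

\begin{proposition}\label{prop:coh}
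There is a class $\eta_\coh\in H^2_c(\cX_1^m,\cN^1(-\partial))_\fn$, whose extension by zero is $\nu\otimes v_1$, such that
\[ \Per_\eta(\omega)=\lambda^{1-n}\big\langle\eta_\coh,\ U^{n-1}\kappa(\omega)\big\rangle \]
for every $\omega$ as in Theorem \ref{thm:main}(i). If $\epsilon\boxtimes\mu_2$ descends to $\cZ_1$, this equals $\langle\eta_\coh,\iota_{1,*}(\epsilon\boxtimes\mu_2)\rangle$.
\end{proposition}

\begin{proof}
By \eqref{eq:three}, $\eta^\dagger$ induces a linear form on the image $\mathcal I$ of $H^3(\cX_1^m,\sA)_\fn$ in $H^3(\cX_1^m,\sA/F\sA)_\fn$. Extend it to the latter space and pull back to $H^1(\cX_1^m,\cN^2)_\fn$. This defines $\eta_\coh$. Every class in $H^1(X_1,\cN^2)$ lifts to de Rham cohomology, so $\eta_\coh$ pairs with it as $\nu\otimes v_1$ does.

The boundary of $U^{n-1}\kappa(\omega)$ in $H^4(\cX_1^m,F\sA)$ is, up to sign, the restriction of $U^{n-1}\iota_{n,*}\omega\in H^4(X_1,F\sA)$. This group injects into $H^4_\dR(Y_1,\cV^*)$, so it has no $\fn$-component. Hence the $\fn$-component of $U^{n-1}\kappa(\omega)$ maps into $\mathcal I$, where $\eta_\coh$ agrees with $\eta^\dagger$. The last assertion follows because $\iota_n$ is the base change of $\iota_1$ and $U$ is invertible on $\fn$-components.
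\end{proof}

If extension by zero is injective on $H^2_c(\cX_1^m,\cN^1(-\partial))_\fn$, which is the usual non-criticality condition, then $\eta_\coh$ is the unique overconvergent eigenclass lifting $\nu\otimes v_1$. The proposition does not require this.

\subsection{The ordinary case}

Suppose that we are in the setting of \cite[Theorem 4.5.1]{LZb}, so $v_p(\alpha\beta)=r_2+1$. Then $\eta$ is the vector $\nu_\dR$ of \emph{op.\ cit.}, and $v_1$ is proportional to the ordinary Klingen vector used there. We quote two results on coherent cohomology from that paper. Neither involves the eigenspace conjecture.
\begin{itemize}
\item The class $\nu\otimes v_1$ has a unique lifting to $H^2_c(\cX_1^m,\cN^1(-\partial))$ with the ordinary Klingen eigenvalue \cite[Proposition 7.2.1]{LZb}.
\item If $\nabla\epsilon=\mu_1^{[p]}$, the cup product of $\epsilon\boxtimes\mu_2$ with the pullback of this lifting is
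\[ (-1)^{r_2-q}(-2)^q(r_2-q)!\,\Per_\nu , \]
where $\Per_\nu$ is the $p$-adic period of $\theta^{q-r_2-1}\mu_1^{[p]}\boxtimes\mu_2^{[p]}$ \cite[Propositions 7.3.9 and 7.3.10]{LZb}.
\end{itemize}
The first is a classicality theorem taken from \cite{LZ26}, whose published version assumes $r_1-r_2\ge3$. We use these results only in the next corollary.

\begin{corollary}\label{cor:ord}
In this setting the formula
\[ \Reg_\eta(\mu_1\boxtimes\mu_2)=\frac{(-2)^q(-1)^{r_2-q+1}(r_2-q)!}{\big(1-\frac{p^h}{\alpha\fb_1\fb_2}\big)\big(1-\frac{p^h}{\beta\fb_1\fb_2}\big)}\,\Per_\nu \]
of \cite[Theorem 4.5.1]{LZb} holds without the eigenspace vanishing conjecture.
\end{corollary}

\begin{proof}
A non-zero kernel of extension by zero on the $\fn$-component would contain an eigenvector, contradicting uniqueness. So $\eta_\coh$ is the lifting above. Now combine Theorem \ref{thm:main}(ii) with Proposition \ref{prop:coh} and the adjunction between pushforward and pullback.
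\end{proof}

The interpretation of $\Per_\nu$ as a non-critical $p$-adic $L$-value is given in \cite[\S5]{LZb}.

\section{The ordinary and supersingular loci}\label{sec:geom}

\subsection{The Hasse divisor}

In this subsection $Y$ denotes the special fibre of $Y_0$. The smooth toroidal compactifications of \cite{FC} and the comparison theorem of \cite{BC} identify $H^3_{\rig,c}(Y,\cV)$ with $H^3_{\dR,c}(Y_0,\cV)$.

\begin{proposition}\label{prop:hasse}
The map $H^3_{\rig,c}(Y^\ord,\cV)\to H^3_{\rig,c}(Y,\cV)$ is an isomorphism on weight $w$ parts.
\end{proposition}

\begin{proof}
Let $\Delta=Y-Y^\ord$. The group $H^i_{\rig,c}(\Delta,\cV)$ has weights at most $r_1+r_2+i$ \cite{Ked}, and for $i=4$ it is pure of that weight by duality. By excision, it suffices to show that $H^3_{\rig,c}(\Delta,\cV)$ has no weight $w$ part.

By the trace formula \cite{ELS} and these bounds, the dimension of that part is the number of reciprocal zeros of weight $w$ of the $L$-function of $(\Delta,\cV)$. The same holds for the $\ell$-adic realisation $\cV_\ell$, with $\ell\ne p$, which has the same $L$-function. So it suffices to prove that $H^3_c(\Delta,\cV_\ell)=0$ over $\overline{\mathbf F}_p$.

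Let $j:Y\to X$ be a smooth toroidal compactification, and $i:\bar\Delta\to X$ the zero locus of the Hasse invariant. We claim that
\begin{equation}\label{eq:purity}
i^!j_!\cV_\ell\cong i^*j_!\cV_\ell(-1)[-2].
\end{equation}
The surface $\Delta$ is smooth away from the superspecial points. At such a point the Hasse--Witt matrix is, to first order, the generic symmetric matrix, so the tangent cone is $xy=z^2$ (see \cite{Kob}). One blow-up resolves the singularity, with exceptional curve a smooth conic. Thus $\Delta$ is a $\QQ_\ell$-homology manifold, which gives \eqref{eq:purity} over $Y$.

The divisor $\bar\Delta$ meets the boundary only where the toric rank is $1$. There the Hasse invariant is that of an elliptic curve, which has simple zeros. So $\bar\Delta$ is smooth at these points and transversal to the boundary. The local monodromy of $\cV_\ell$ is tame and unipotent, so \eqref{eq:purity} reduces to purity for constant sheaves on $X$ and on its boundary. This proves the claim.

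We now have an exact sequence
\[ H^4(X-\bar\Delta,j_!\cV_\ell)\longrightarrow H^3_c(\Delta,\cV_\ell)(-1)\longrightarrow H^5_c(Y,\cV_\ell). \]
The first term can be computed on the ordinary locus of the minimal compactification. That locus is affine of dimension $3$, so the term vanishes by Artin's theorem. The last term is the same as in characteristic $0$. It is therefore dual to a sum of groups $H^1(\Gamma,V^\vee)$, with $\Gamma$ arithmetic in $\operatorname{Sp}_4(\QQ)$ and $V$ an algebraic representation. These groups vanish \cite[\S16]{BMS}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}

Let $M$ be the dual of $H^3_\dR(\cY_1^\ord,\cV^*)$, with the contragredient Frobenius. We regard $\cY_1^\ord$ as a subspace of $Y(\Iw)$. Transposing the restriction map gives a $\varphi$-equivariant map
\[ j:M\longrightarrow H^3_{\dR,c}(Y(\Iw),\cV). \]
Here the Poincar\'e pairing is scaled to agree with that of $Y_1$ on classes of Klingen level.

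Let $m$ be an element of the Siegel Levi with $m^{-1}N_\Si(\Zp)m\subset N_\Si(\Zp)$. Then $\Iw\,m^{-1}\Iw/\Iw$ has representatives in the Siegel parabolic, so this correspondence preserves $\cY_1^\ord$. By transposition, $[\Iw\,m\,\Iw]$ acts on $M$, compatibly with $j$. These double cosets span a subalgebra of $\sH$. On inverting $A$ it becomes the Iwahori--Hecke algebra of the Siegel Levi, which is generated by $R$ and $e_\Si$ \cite[\S\S6--7]{BK}.

The element $\bd$ lifts Frobenius, so it acts on $H^3_\dR(\cY_1^\ord,\cV^\vee(3))$ as $p^3\varphi$. The transpose of $A$ is a sum of $p^3$ terms $u\bd^{-1}$ with $u\in N_\Si(\Zp)$, so $A^t\bd=p^3$. Hence
\[ A=\varphi\quad\text{on }M . \]
In particular $A$ is invertible, and both $R$ and $e_\Si$ act on $M$.

The canonical subgroup and Poincar\'e duality identify $e_\Si M$ with $H^3_{\rig,c}(Y^\ord,\cV)$. On this space, $e_0j$ is a non-zero multiple of extension by zero. Let $M_0$ be the weight $w$ part of $(e_\Si M)_\fm$. By Proposition \ref{prop:hasse}, the map $e_0j:M_0\to\DD$ is an isomorphism. The space $M_0$ is stable under $R^\Si$, so $M_1=M_0+BM_0$ is an $R$-module. Its image under $j$ lies in
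\[ I=\ker\big(\varphi-A\mid\DD\otimes\pi^\Iw\big). \]
By Lemma \ref{lem:hecke}(a), $j(M_1)=j(M_0)\oplus Bj(M_0)$ has dimension $2\dim\DD$. So $j$ is injective on $M_1$. By Lemma \ref{lem:hecke}(b), $I=\Hom_{\Cp[A]}(\bar R,\DD)$, with $A$ acting on $\DD$ as $\varphi$. This has dimension at most $2\dim\DD$. Hence $j:M_1\to I$ is an isomorphism.

Since $Q(\varphi)\eta=0$, we can define $y\in I$ as the composite
\[ \bar R\longrightarrow\bar R/(A+B-\alpha-\beta,\ AB-\alpha\beta)=\Cp[A]/Q(A)\longrightarrow\DD,\qquad 1\longmapsto\eta . \]
The operators $A+B$ and $AB$ act on $y$ as $\alpha+\beta$ and $\alpha\beta$, and $e_0y=\eta\otimes v_0$. By Lemma \ref{lem:hecke}(c), $e_\Kl y=\eta\otimes v_1$. Let $\eta^\dagger\in M_1$ be the preimage of $y$. It extends $\langle\eta,\pr_1(-)\rangle$. It is killed by $\fm$, by $AB-\alpha\beta$ and by $Q(\varphi)$, because $y$ is. This proves the theorem.\qed

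\subsection{Proof of Theorem \ref{thm:koecher}}

We combine an algebraisation argument of Grothendieck--Lefschetz type with the contraction property of $U$ that underlies higher Coleman theory \cite{Pil,BP}. We work with Berkovich spaces over $\Cp$. After applying $U^{n-1}$, we may suppose that $n=1$.

\emph{Step 1: sections near the supersingular locus are classical.} In the minimal compactification modulo $p$, the supersingular locus is a curve, cut out as a set by powers of the two Hasse invariants \cite[\S6]{Pil}. By ampleness, suitable powers of these lift to sections $x_0,x_1$ over $\Zp$. Choose further sections $x_2,x_3$ so that the four have no common zero, and take powers to equalise the weights. This gives a finite map to $\PP^3$, and hence on generic fibres a finite map $\psi:Y_1^{\min}\to\PP^3$. For $0<\rho<1$ put
\[ \mathcal B_\rho=\big\{\max(|x_0|,|x_1|)<\rho\max(|x_2|,|x_3|)\big\},\qquad\cT_\rho=\psi^{-1}(\mathcal B_\rho). \]
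The $\cT_\rho$ are relatively compact in the locus $\cT$ of supersingular reduction, and they exhaust it.

A section of $\cO(k)$ on $\mathcal B_\rho$ is a series $\sum c_{ab}x_0^ax_1^b$ with $c_{ab}\in H^0(\PP^1,\cO(k-a-b))$. It is therefore a polynomial. The boundary of $Y_1^{\min}$ has codimension $2$, so the direct image of $\cN^3$ on $\PP^3$ is a reflexive coherent sheaf. Such a sheaf is the kernel of a map between finite sums of sheaves $\cO(k)$. It follows that
\[ H^0(\cT_\rho,\cN^3)=H^0(Y_1,\cN^3). \]
By Koecher's principle, this is the space of classical forms.

\emph{Step 2: contraction.} Let $\cY_\infty$ be the good reduction locus at infinite level at $p$. It is compact, and the Hodge--Tate map $\pi_{\mathrm{HT}}$ to the variety of Lagrangian planes is continuous and $G(\Qp)$-equivariant \cite{Sch}. A rational vector lies in the Hodge--Tate plane exactly when it comes from the multiplicative part of the $p$-divisible group.

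Let $\Lambda_i$ be the set of Lagrangian planes containing $e_i$. Then $\pi_{\mathrm{HT}}^{-1}(\Lambda_1)$ maps into $\cY_1^m$. The image $\cY'$ of $\pi_{\mathrm{HT}}^{-1}(\Lambda_4)$ at level $1$ is compact and disjoint from $\cT$. It is also disjoint from $\cY_1^m$, since the multiplicative part is isotropic.

Translation by $\bt$ acts on planes by $\diag(1,p,p,p^2)$. A plane outside $\Lambda_4$ contains a vector with non-zero first coordinate. So its translates by $\bt^k$ tend to $\Lambda_1$, uniformly on compact sets. By compactness of $\cY_\infty$, the preimage of any neighbourhood of $\cY_1^m$ contains the preimage of a neighbourhood of $\Lambda_1$. Hence, on any compact subset of the good reduction locus disjoint from $\cY'$, the section $U^k\phi$ is defined for all large $k$.

\emph{Step 3: conclusion.} By the irreducibility of the Igusa tower \cite[Chapter V]{FC}, $\cY_1^m$ meets each geometric component of $Y_1$ in a non-empty connected set. Choose an open neighbourhood $\mathcal U$ of $\cY_1^m$ in the good reduction locus with the same property, and with closure disjoint from $\cY'$.

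The correspondence $U$ preserves $\cT$ and permutes the geometric components. By Step 2, its powers move any point of $\cT$ into $\mathcal U$. So, for $\rho$ near $1$, every component of $\mathcal U$ meets $\cT_\rho$. For large $k$, the section $U^k\phi$ is defined on $\mathcal U\cup\cT_\rho$. It agrees with a classical form on $\cT_\rho$ by Step 1, and hence on $\mathcal U$ by the identity principle.\qed

\section{Evaluation of the regulator}

Fix $\omega$ of level $n$. Write $Y=Y_n$, $\cY^m=\cY_n^m$ and $\cY^\ord=\cY_n^\ord$. Choose $T\in1+\fm$ which kills $H^4(Y,\cV^*)$.

Writing $T$ as a combination of double cosets, we obtain a finite unramified map $f:Z\to Y$, which is a disjoint union of prime-to-$p$ Hecke translates of $\iota_n$. We have $T\iota_{n,*}(x)=f_*(x^T)$, where $x\mapsto x^T$ is given on each component by pullback, branching and multiplication by a scalar. Put $\cZ=f^{-1}(\cY^m)=f^{-1}(\cY^\ord)$.

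\subsection{A vanishing lemma}

\begin{lemma}\label{lem:H1}\
\begin{enumerate}
\item[(a)] The map $\pr_n\circ f_*$ vanishes on $H^1(Z_{\overline\QQ},f^*\cV^*(-1))$.
\item[(b)] The map $\eta_n^\dagger\circ f_*$ vanishes on $H^1_\dR(\cZ,f^*\cV^*(-1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient system is a sum of twists of systems $\Sym^a\boxtimes\Sym^b$. The geometric components of $Z$ are finite quotients of products of two modular curves, and those of $\cZ$ are the corresponding quotients of products of curves $\mathcal I_n$. In both cases, $H^1$ is spanned by classes coming from $H^1$ of one factor and $H^0$ of the other.

(a) The Eisenstein part of $H^1$ contributes only to weights $>-w$, so we need only consider cuspidal classes. We compute over $\mathbf C$. The pairing of such a class with a class attached to $\Pi_{\mathrm f}$ is an integral over the surface $Z$. Only the components of types $(2,1)$ and $(1,2)$ of the latter class contribute, and these come from the generic representation $\Pi$. So the pairing is a combination of periods
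\[ \int_{H(\QQ)Z_G(\mathbf A)\backslash H(\mathbf A)}\phi(g_1,g_2)\,\phi'(g_i)\,dg , \]
with $\phi\in\Pi$ and $\phi'$ in a cohomological cuspidal representation $\sigma$ of $\GL_2$.

Inserting an Eisenstein series in the other variable gives Novodvorsky's integral (see \cite[\S8]{LPSZ}). The period is a multiple of its residue at $s=1$, in the unitary normalisation. The integral is a partial $L$-function of $\Pi\times\sigma$ times finitely many local integrals. The local integrals are holomorphic at $s=1$, since the representations are tempered. The $L$-function has no pole there, since the transfer of $\Pi$ to $\GL_4$ is cuspidal. So the period is zero.

(b) The map $f_*$ comes from a finite map of smooth formal schemes, so it commutes with Frobenius. By Theorem \ref{thm:lift}, we need only consider the weight $-w$ part, which is the part of lowest possible weight. We show that it comes from $Z$; then (b) follows from (a).

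The lowest weight part of $H^1_\dR(\mathcal I_n,\Sym^a)$ is the image of compactly supported cohomology. The map forgetting supports factors through the cohomology of the modular curve, so this part comes from the modular curve. The group $H^0_\dR(\mathcal I_n,\Sym^b)$ is zero for $b>0$, since the geometric monodromy group of the overconvergent isocrystal is $\operatorname{SL}_2$ \cite{Cre}. For $b=0$ it comes from the modular curve, by the irreducibility of Igusa curves.
\end{proof}

\subsection{The extension class}

Let $\sB$ be the direct image on $Y$ of the de Rham complex of $f^*\cV^*(-1)$. \'Etale locally on $Y$, the map $f$ is a disjoint union of embeddings of smooth divisors. Take the direct sum of the residue sequences of these divisors, and push out along the sum map to $\sA$. The results glue to an exact sequence
\begin{equation}\label{eq:residue}
0\longrightarrow\sA\longrightarrow\sC\xrightarrow{\ \operatorname{Res}\ }\sB[-1]\longrightarrow0 ,
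\end{equation}
which remains exact on each step of the Hodge filtration. We normalise $\operatorname{Res}$ to commute with the differentials. The \'etale counterpart of $\sC$ is the cone of the Gysin map $f_*f^*\cV^*(-1)[-2]\to\cV^*$. In either realisation we have an exact sequence
\[ H^1(Z,f^*\cV^*(-1))\to H^3(Y,\cV^*)\to H^3(Y,\sC)\to H^2(Z,f^*\cV^*(-1))\to H^4(Y,\cV^*). \]

To apply \S\ref{ss:HK}, choose a closed embedding of $Z$ in $Y\times\PP^m$ over $Y$. For $X=Y$ or $\cY^\ord$, let $X^\circ$ be the complement of $Z$ in $X\times\PP^m$. We have $H^6_\dR(X,\cV^*)=0$. So the Gysin sequence (see \cite{GK} for dagger spaces) and the projective bundle formula identify $H^3(X,\sC)$ with the quotient of $H^{2m+3}_\dR(X^\circ,\cV^*(m))$ by the image of $H^5_\dR(X,\cV^*(1))$. Thus $H^3(X,\sC)$ carries operators $\varphi$ and $N$. They commute with the map from $H^3(X,\sA)$ and with restriction from $Y$ to $\cY^\ord$. For $X=Y$ they are the operators coming from the \'etale realisation.

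The test data give a map $W\to H^2(Z_{\overline\QQ},f^*\cV^*(-1))$, which sends $\nu_1\otimes\nu_2$ to the class of $\omega^T$. Its composite with $f_*$ is zero, by the choice of $T$. Pull the \'etale sequence back to $W$ and push it out along $\pr_n$. By Lemma \ref{lem:H1}(a), we obtain an extension
\[ 0\longrightarrow V_\Pi^*\longrightarrow E\longrightarrow W\longrightarrow0 . \]

\begin{proposition}\label{prop:ext}
The class of $E$ is $z(\omega)$.
\end{proposition}

\begin{proof}
Put $K=R\Gamma(Z_{\overline\QQ},f^*\cV^*(-1))[2]$. The Gysin map, localisation at $\fm$ and $\pr_n$ give a morphism $b:K\to V_\Pi^*[1]$ in the derived category of Galois modules.

Each test vector gives a morphism from $V(\Sigma_i)[-1]$ to the cohomology complex of a modular curve. This is the Eisenstein class, or the inclusion of a cuspidal direct summand. The product of the two gives a morphism $a:W\to K$. By the projection formula and the congruence $T\equiv1\bmod\fm$, we have $z(\omega)=b\circ a$.

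By Lemma \ref{lem:H1}(a), $H^{-1}(b)=0$. So $H^0$ of the fibre of $b$ is an extension of $H^0(K)$ by $V_\Pi^*$. Its pullback along $H^0(a)$ is $H^0$ of the fibre of $b\circ a$, and it is also $E$.
\end{proof}

This proof and that of Lemma \ref{lem:H1}(a) apply to arbitrary test data at $p$. In particular, the Galois cohomology classes depend on the $\GL_2$ test vectors only through the forms $\mu_i$.

\subsection{Proof of Theorem \ref{thm:main}(i)}

\emph{The Frobenius splitting.} Let $x\in H^3(Y,\sC)$ have residue in the image of $D_W$. By Lemma \ref{lem:prim}, this residue vanishes on $\cZ$. So the restriction of $x$ to $\cY^\ord$ comes from a class $x'\in H^3_\dR(\cY^\ord,\cV^*)$. This class is unique modulo $f_*H^1_\dR(\cZ,f^*\cV^*(-1))$. By Lemma \ref{lem:H1}(b), the number
\[ \varrho(x)=\eta_n^\dagger(x') \]
is well defined. On $H^3_\dR(Y,\cV^*)$ it equals $\langle\eta,\pr_n(-)\rangle$. So $\varrho$ defines a linear form on $D_E$ which restricts to $\eta$ on $D^*$.

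The map $x\mapsto x'$, with values in the quotient by $f_*H^1$, commutes with $\varphi$ and $N$. Now $N=0$ on $H^3_\dR(\cY^\ord,\cV^*)$, and $\eta_n^\dagger$ vanishes in weights $>-w$. Hence $\varrho$ kills both $ND_E$ and the part of $D_E$ of weight $>-w$. Therefore $\varrho\circ s=0$, and
\begin{equation}\label{eq:regrho}
\Reg_\eta(\omega)=\varrho(x)\qquad\text{for any }x\in FH^3(Y,\sC)\text{ with residue }[\omega^T].
\end{equation}

\emph{The filtered splitting.} The complex $\sC$ is filtered quasi-isomorphic to the de Rham complex of a mixed Hodge module. The Hodge filtration is computed by a strict filtered complex on a compactification \cite{Sai90}. Restricting to $Y$, we get a map $FH^3(Y,\sC)\to H^3(Y,F\sC)$, compatible with the analogous map for $\sB$. So a class $x$ as in \eqref{eq:regrho} lifts to a class in $H^3(Y,F\sC)$ whose residue is the class of $\omega^T$ in $H^2(Y,F\sB)$.

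Restrict to $\cY^m$, and use \v{C}ech complexes for a finite affinoid covering, with total differential $d$. We can represent $x$ by a $3$-cocycle $c$ of $F\sC$. After changing $c$ by a coboundary, we have $\operatorname{Res}c=\omega^T$. Choose a $2$-cochain $g$ of $\sC$ with $\operatorname{Res}g=(\epsilon\boxtimes\mu_2)^T$. Then
\[ x'=c-dg \]
has zero residue. So it is a cocycle of $\sA$, and its class maps to $x|_{\cY^m}$. Thus $\varrho(x)=\eta_n^\dagger(x')$.

Modulo $F$ we have $x'\equiv-dg$. By the definition of the boundary map, $dg$ represents the image of $f_*(\epsilon\boxtimes\mu_2)^T=T\kappa(\omega)$ in $H^3(\cY^m,\sA/F\sA)$. Hence $\kappa(\omega)$ is admissible, and we may take $y=-x'$ in Definition \ref{def:pairing}. This gives
\[ \Per_\eta(\omega)=-\eta_n^\dagger(x')=-\Reg_\eta(\omega) \]
for every choice of $\epsilon$.\qed

\subsection{The Euler factor}

Put $\fb=\fb_1\fb_2$ and $\omega=\mu_1\boxtimes\mu_2$, with the $\mu_i$ as in Theorem \ref{thm:main}(ii). That statement follows from part (i) and the next result.

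\begin{proposition}
We have $\Reg_\eta\big(\mu_1^{[p]}\boxtimes\mu_2\big)=\big(1-\frac{p^h}{\alpha\fb}\big)\big(1-\frac{p^h}{\beta\fb}\big)\Reg_\eta(\omega)$.
\end{proposition}

\begin{proof}
We identify $H$ with its conjugate $\gamma_p^{-1}H\gamma_p$. Then $HP$ is open in $G$, and $\Kl(p^n)=K_{H,n}P(\Zp)$. The group $H\cap P$ consists of the pairs $\big(\stbt ab0d,\stbt a{b'}0d\big)$. Such a pair has image $\diag\big(a,\stbt a{b+b'}0d,d\big)$ in the Levi factor of $P$. In particular $\bd=\big(\stbt100p,\stbt100p\big)$.

Fix the data away from $p$. Applying $\log_\eta$ to the classes of \cite[\S3.6]{LZb} gives a bilinear form $\ell(v,\omega')$ in $v\in\pi$ and the $\GL_2\times\GL_2$ data $\omega'$. By the equivariance recorded there,
\[ \ell(gv,g\omega')=|\det g|^{2-h}\ell(v,\omega')\qquad(g\in H(\Qp)). \]
Let $\xi'$ be an element of the algebraic dual of $\pi^\vee$ which is fixed by an open subgroup of $P(\Qp)$. Since $HP$ is open, $e_J\xi'$ lies in $\pi$ for every compact open $J\subset H(\Qp)$. Put $\ell(\xi',\omega')=\ell(e_J\xi',\omega')$ for any $J$ fixing $\omega'$. This is independent of $J$, and it satisfies the same equivariance for $g\in H\cap P$.

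Let $\xi$ be the $P(\Zp)$-invariant linear form on $\pi^\vee$ given at level $n$ by $x\mapsto\lambda^{1-n}\langle v_1,U^{n-1}x\rangle$. Put $\cR(\omega')=\ell(\xi,\omega')$. The ratio of the volumes of $K_{H,n}$ and $\Kl(p^n)$ does not depend on $n\ge1$. So $\Reg_\eta$ is a fixed non-zero multiple of $\cR$, and it suffices to prove the formula for $\cR$.

\emph{Relations satisfied by $\xi$.} We have $\xi\circ U=\lambda\xi$ and $\bt P(\Zp)\bt^{-1}\subset P(\Zp)$. It follows that $\bt^{-1}\xi=p^{-4}\lambda\xi$. Hence $\xi$ is invariant under $\bigcup_k\bt^{-k}N_P(\Zp)\bt^k=N_P(\Qp)$.

The operator $[\Kl\,\bd\,\Kl]$ has eigenvalue $\alpha+\beta$ on $v_1$. Its transpose is the sum over the $p^2(p+1)$ cosets in $P(\Zp)\bd^{-1}P(\Zp)$, and it commutes with $U$. So $p^2(p+1)e_{P(\Zp)}\bd\xi=(\alpha+\beta)\xi$. Writing out the average over the Levi factor gives
\[ \bd\xi+\sum_{b\bmod p}\big(\stbt1b01,1\big)\,\bd^{-1}\bt^{-1}\xi=p^{-2}(\alpha+\beta)\,\xi . \]
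Apply $\ell(-,\omega)$, use equivariance, and multiply by $p^2$. We obtain
\begin{equation}\label{eq:hecke}
p^h\,\cR(\bd^{-1}\omega)+\alpha\beta p^{-h}\,\cR(\bd\omega)=(\alpha+\beta)\,\cR(\omega).
\end{equation}

\emph{The two translates of $\omega$.} The average of $\stbt100p^{-1}\mu_i$ over $\stbt1{\Zp}01$ is $(\fa_i\fb_i)^{-1}U_p\mu_i=\fb_i^{-1}\mu_i$. Since $\cR$ is invariant under these unipotent groups,
\[ \cR(\bd^{-1}\omega)=\fb^{-1}\cR(\omega). \]

Next, $\big(\stbt1b01,\stbt1{-b}01\big)$ lies in $N_P(\Qp)$ for all $b\in\Qp$. So, inside $\cR$, an average over $\stbt1{p^{-1}\Zp}01$ may be moved from one factor to the other. This average fixes $\stbt100p\mu_i$ and kills $\mu_i^{[p]}$. Hence
\[ \cR\big(\mu_1^{[p]}\boxtimes\stbt100p\mu_2\big)=0=\cR\big(\stbt100p\mu_1\boxtimes\mu_2^{[p]}\big), \]
a local analogue of \cite[Proposition 7.3.10]{LZb}. The second equality gives
\[ \cR\big(\mu_1^{[p]}\boxtimes\mu_2\big)=\cR(\omega)-\fb^{-1}\cR(\bd\omega). \]
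Substituting from \eqref{eq:hecke}, the right-hand side becomes
\[ \Big(1-\frac{p^h(\alpha+\beta)}{\alpha\beta\fb}+\frac{p^{2h}}{\alpha\beta\fb^2}\Big)\cR(\omega)=\Big(1-\frac{p^h}{\alpha\fb}\Big)\Big(1-\frac{p^h}{\beta\fb}\Big)\cR(\omega).\qedhere \]
\end{proof}

\end{document}
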